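\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem*{remarkintro}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbf T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}
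\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{An integral control theorem for higher Hida theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Hida theory in all degrees of coherent cohomology for PEL Shimura
varieties of types A and C and for compact Shimura varieties of Hodge type, at
an odd prime $p$ where the group splits. To each Weyl chamber we attach a perfect
complex over the Iwasawa algebra. Its specialization at every regular weight of
the chamber is the ordinary integral cohomology of level prime to $p$, torsion
included. In the compact case, outside a finite set of primes independent of the
weight, this cohomology is torsion free and lies in a single degree.

\medskip\noindent\textsc{R\'esum\'e.}
Nous construisons la th\'eorie de Hida en tout degr\'e de cohomologie coh\'erente
pour les vari\'et\'es de Shimura PEL de types A et C et pour les vari\'et\'es
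compactes de type Hodge, en un nombre premier impair o\`u le groupe est
d\'eploy\'e. Le th\'eor\`eme de contr\^ole est entier et vaut en tout poids
r\'egulier.
\end{abstract}

\maketitle

Let $p$ be an odd prime and $G$ the group of a Shimura datum of Hodge type, split
over $\Q_p$. Assume either that the Shimura variety is compact, or that it comes
from a PEL datum of type A or C unramified at $p$, as Siegel varieties do. Fix a
neat level $K^pG(\Z_p)$, hyperspecial at $p$. Denote by $X$ a smooth projective
toroidal compactification over $\Z_p$, by $d$ its relative dimension, by $\infty$
its boundary, and by $\cH^p$ the Hecke algebra of $K^p$.

Choose a split maximal torus $T$ and a Borel subgroup of $G_{\Z_p}$. Let $\mu$ be
the dominant cocharacter defining the Hodge filtration, $M$ its centralizer, and
$\Phi^+=\Phi_c^+\sqcup\Phi_{nc}^+$ the positive roots, those of $M$ being
$\Phi_c^+$. A representation $F$ of $M$ on a finite free $\Z_p$-module defines a
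vector bundle $\cF$ on $X$. Signs are chosen so that $\Omega^1_X(\log\infty)$ has
weights $\Phi_{nc}^+$. We say that $F$ has \emph{highest weight} $\kappa$ if
$\kappa$ occurs once in $F$ and every weight of $F$ is $\leq\kappa$ for the order
of $M$. Let $w$ be an element of the Weyl group with $w\Phi^+\supset\Phi_c^+$. We
call a weight \emph{$w$-regular} if it has the form
$$\kappa=\kappa_w+w\lambda,\qquad
\kappa_w=\sum_{\alpha\in\Phi_{nc}^+\cap w\Phi^+}\alpha,$$
with $\lambda$ dominant and regular for $G$. We shall see that in such a weight
the normalized spherical Hecke operators at $p$ act on $\RG(X,\cF)$ and define an
ordinary projector $e$. Put $\Lambda=\Z_p[[T(\Z_p)]]$. Our aim is to interpolate
the complexes $e\RG(X,\cF)$ without inverting $p$.

\begin{mainthm}
There is a perfect complex of $\Lambda$-modules $\MM_w$ with an action of $\cH^p$
such that, for every $w$-regular $\kappa$ and every $F$ of highest weight
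$\kappa$, there is an $\cH^p$-equivariant isomorphism
$$\MM_w\otimes^{\mathrm L}_{\Lambda,\kappa}\Z_p\;\simeq\;e\RG(X,\cF).$$
There is also such a complex for the cuspidal cohomology $e\RG(X,\cF(-\infty))$.
For a given compact Shimura variety and all but finitely many of the primes $p$
considered, $\MM_w$ is a finite projective $\Lambda$-module placed in degree
$\ell(w)$.
\end{mainthm}

Actions and isomorphisms are meant in the derived category. In particular, the
Hecke module $eH^i(X,\cF/p^n)$ depends only on $w$ and on $\kappa$ modulo
$(p-1)p^{n-1}$. Every ordinary system of eigenvalues, even one that occurs only
in torsion, thus occurs in all the congruent weights of its chamber, in the same
degree.

\begin{remarkintro}
Regularity cannot be dropped. For modular curves it means $k\geq3$ or $k\leq-1$.
The conclusion fails in general for $k=2$, because the ordinary forms of weight
$p+1$ also account for the $p$-new forms of weight $2$. We do not treat singular
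weights or non-split primes. Our construction of $\MM_w$ involves an ultrafilter,
and we make no claim of uniqueness.
\end{remarkintro}

In degree $0$ the theory is due to Hida \cite{Hi}; see also Pilloni \cite{Pi1}
and, for Hodge type, Zhang \cite{Zh}. Pilloni \cite{Pi2} introduced higher Hida
theory for $\mathrm{GSp}_4$, with integral control in large weight, and it was
developed in \cite{BCGP,LPSZ}. Boxer and Pilloni \cite{BP1} treated modular
curves and predicted a theory in all degrees for all Shimura varieties. Grossi
\cite{Gr} proved integral control in the optimal range for Hilbert varieties at
split primes. For Siegel varieties, Boxer and Pilloni \cite{BP2} construct
$\Lambda$-adic complexes from the cohomology with partial support of Igusa
varieties. They relate them to classical cohomology of Iwahori level in
characteristic zero, singular weights included. To our knowledge, integral control
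in all degrees and all regular weights is new for Siegel varieties of genus at
least $2$, and the interpolation itself is new for unitary groups of general
signature. The last assertion of the theorem should be compared with the vanishing
theorem of Lan and Suh \cite{LS}. Theirs needs no projector, but requires $p$ to
be large with respect to the weight.

Our starting point is the problem for which Pilloni and Stroh \cite{PS} introduced
partial canonical subgroups: to understand the dynamics of Hecke correspondences
at $p$ away from the ordinary locus, in order to prove classicality theorems. As
in \cite{BPS}, we follow these dynamics with the degree function of Fargues
\cite{Fa}. We do not use the overconvergence theorem of \cite{PS} itself.

Here is the plan of the proof. Over the ordinary locus, the Igusa tower identifies
the highest weight lines of two bundles of congruent weights. This identification
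has poles elsewhere, and so has its inverse. We place it in the \emph{middle} of a
long chain of isogenies. The degree is concave along the chain. This forces the
Hecke operator to vanish to high order at non-ordinary points, either before or
after the middle, and the poles are absorbed. We obtain a correspondence on the
whole of $X$ that changes the weight.

It remains to compute with such correspondences. They are local cohomology classes
on the smooth scheme $X\times X$, in the lowest possible degree, so they are
determined at the generic points of their supports. Since $G$ is split, these
points are ordinary, and the required identities become linear algebra. No
information on the singularities of the models with level at $p$ is needed. Once
the weight can be made arbitrarily large, it also absorbs the poles of
$\Lambda$-adic coefficients, and this produces $\MM_w$.

\section{Hecke correspondences on toroidal compactifications}

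The element $w$ is fixed throughout.

\subsection{Recollections}\label{recall}
We use the integral models of \cite{Ki} and the compactifications of
\cite{FC,La}. In the compact case the integral model is projective \cite{MP}. A
Hodge embedding $G\to\mathrm{GSp}(V)$, with a lattice self-dual at $p$, gives a
semi-abelian scheme $A$ of relative dimension $g$ over $X$, with dual $A^t$. The
bundles $\cF$ are associated with the $M$-torsor $\cM$ of trivializations of
$\Lie A\oplus\omega_{A^t}$ that respect the tensors. The weights of $\mu$ on $V$
are $-1$ and $0$, and $\Lie A$ corresponds to the first. We need three standard
facts.

(a) The Kodaira--Spencer isomorphism identifies $\Omega^1_X(\log\infty)$ with the
bundle of a representation whose weights are $\Phi_{nc}^+$. In characteristic zero
it is Hecke equivariant.

(b) The ordinary locus $X^\ord\subset X_{\Fp}$ is the dense open set where the
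Hasse invariant $\mathrm{Ha}$ is invertible. On the formal completion along
$X^\ord$, the formal groups of $A$ and $A^t$ are formal tori. The identity
$\Lie A\oplus\omega_{A^t}=(X_*(\hat A)\oplus X^*(\hat A^t))\otimes\cO$ reduces
$\cM$ to a pro-\'etale $M(\Z_p)$-torsor $\Ig$, the Igusa tower. At a point with
good ordinary reduction, the multiplicative part of the Tate module reduces the
\'etale $G(\Z_p)$-torsor to a parabolic with Levi quotient $M$. The associated
$M(\Z_p)$-torsor is the fibre of $\Ig$, once $\Z_p(1)$ is trivialized. See
\cite{Hi,Zh} and \cite[\S2.3]{CS}.

(c) Let $f:X'\to X$ be a map of compactifications induced by an element of
$G(\mathbb A_f^p)$, for instance a change of tame level or a refinement of the
cone decomposition. It is compatible with $\cM$ and $\Ig$. The complexes
$\mathrm Rf_*\cO$ and $\mathrm Rf_*\cO(-\infty)$ are vector bundles, equal to
$\cO$ and $\cO(-\infty)$ for a refinement. Indeed $f$ is a toric modification
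followed by a finite map with Cohen--Macaulay source, and the second complex is
obtained from the first by duality.

\subsection{Models}
For a dominant cocharacter $t$ of $T$, let $\Sh_t$ be the finite \'etale
correspondence on the open Shimura variety over $\Q_p$ that classifies the
$p$-quasi-isogenies $\varphi:A_x\to A_y$ whose matrix on Tate modules lies in
$G(\Z_p)t(p)^{-1}G(\Z_p)$. A \emph{Hecke correspondence} is a finite \'etale
scheme over a finite disjoint union of the $\Sh_t$. This class is stable under
composition.

A \emph{model} of a Hecke correspondence is a normal, flat, projective
$\Z_p$-scheme $C$ containing it as a dense open set, on which $x$ and $y$ extend
to maps $p_1:C\to X_1$ and $p_2:C\to X_2$. Here $X_1$ and $X_2$ are smooth
projective toroidal compactifications. Two models are dominated by a third, and we
can make finitely many ideals invertible by passing to a dominating model. The
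quasi-isogeny extends to $C$ by \cite[I.2.7]{FC}. It induces an isomorphism
$\varphi:p_1^*\cM\to p_2^*\cM$ over $C_{\Q_p}$.

A \emph{classical point} is a point of the open correspondence with values in a
finite extension of $\Q_p$. It extends to the ring of integers. Every closed point
of $C_{\Fp}$ is the reduction of a classical point. A section of a vector bundle
over $C_{\Q_p}$ extends to $C$ if and only if it is integral at all classical
points, or at all vertical prime divisors.

At a classical point or vertical prime divisor, with valuation normalized by
$v(p)=1$, the Cartan decomposition gives
$$\varphi=k\,\delta(p)^{-1}k',$$
with $k,k'$ integral points of $M$ and $\delta\in X_*(T)_\Q$ dominant for $M$. At
a horizontal divisor we put $\delta=0$. The valuation of a matrix is the least
valuation of its entries. On a representation of highest weight $\kappa$, the
valuation of $\varphi$ is $-\pr\kappa\delta$. Over the ordinary locus of $C$,
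$\varphi$ comes from an isomorphism between the $M(\Q_p)$-torsors induced by
$\Ig$, so $\delta$ is integral and locally constant there.

We say that $X_2$ is \emph{adapted} to $X_1$ if its cone decomposition refines
that of $X_1$ after pull-back to the correspondence. This can always be achieved
by refining $X_2$. Away from the boundary, the next lemma is the density of the
ordinary locus in spaces of $p$-isogenies \cite[VII.4]{FC}, \cite{We,Le}.

\begin{lemma}\label{dimension}
For $1\leq i\leq r$, let $Z_i\subset X_{i-1}\times X_i$ be the closure of the
image of a Hecke correspondence, with $X_i$ adapted to $X_{i-1}$. Let
$Z\subset X_0\times X_r$ be the composite of these relations. Then
$\dim Z_{\Fp}\leq d$, and every component of dimension $d$ is generically finite
over both factors.
\end{lemma}

\begin{proof}
Let $(x,y)$ be a geometric point of $Z_{\Fp}$. Lift each link of a chain from $x$
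to $y$ to a valuation ring whose generic point lies in the open correspondence.
This gives a $p$-quasi-isogeny $A_x\to A_y$ compatible with the additional
structures.

Suppose first that $y$ is not on the boundary, and let $b$ be its Newton class,
with Newton point $\nu$. The Dieudonn\'e module of $A_x$ is a point of the affine
Deligne--Lusztig variety of $b$. This point determines $x$ up to finitely many
choices, because the open Shimura variety is finite over a Siegel variety. By
\cite{Ha1,Ha2,Zhu}, the dimension of the affine Deligne--Lusztig variety and the
codimension of the Newton stratum are respectively
$$\pr\rho{\mu-\nu}-\tfrac12\mathrm{def}(b)\qquad\text{and}\qquad
\pr\rho{\mu-\nu}+\tfrac12\mathrm{def}(b).$$
The part of $Z$ over this stratum therefore has dimension at most
$d-\mathrm{def}(b)$. As $G$ is split, $\mathrm{def}(b)=0$ means that $b$ comes
from $T$. As $\mu$ is minuscule, $b$ is then ordinary, and the fibre of $Z$ at $y$
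is finite. This argument is symmetric in $x$ and $y$.

Suppose now that $y$ is on the boundary, so that we are in the PEL case. We use
the boundary charts of \cite[IV.5.7]{FC} and \cite[6.4.1.1]{La}. Up to finitely
many choices, $x$ is determined by the polarized semi-abelian variety $A_x$ with
its endomorphisms, a cone $\sigma_x$ of forms on the character group of its torus,
and the Mumford periods $q_x(l)$ for $l\in\sigma_x^\perp$. Along a lift to a
valuation ring, the valuation of the periods is a point of $\sigma_x$, and
$q_x(l)$ is the reduction of the period of index $l$. A quasi-isogeny identifies
the periods of sufficiently divisible index. Since the decompositions are adapted,
we get
$$\sigma_y\subset\sigma_x,\qquad q_x(l)=q_y(l)\quad
\text{for sufficiently divisible }l\in\sigma_x^\perp,$$
first for each link and then for the chain. So $x$ is algebraic over the field of
definition of $y$ and of the quasi-isogeny between the abelian parts. By the
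formulas above, the dimension of the fibre at $y$ is at most the codimension $c$
of the Newton stratum of the abelian part, in a smaller PEL variety. The boundary
strata are smooth over these smaller varieties. Thus $y$ moves in codimension at
least $c+1$, and this part of $Z_{\Fp}$ has dimension less than $d$.
\end{proof}

If $\lambda$ is dominant and $W$ has highest weight $w\lambda$, we put, on a model
of $\Sh_t$,
$$\sigma_W=p^{\pr\lambda t}\varphi:p_1^*\cW\dashrightarrow p_2^*\cW,
\qquad \eps=\pr\rho{t-w^{-1}\delta}.$$
The valuation of $\sigma_W$ is $\pr\lambda{t-w^{-1}\delta}$.

\begin{proposition}\label{convex}
The vector $t-w^{-1}\delta$ is a nonnegative combination of simple coroots. Hence
$\sigma_W$ is a morphism on every model, of valuation at least $\eps$ when
$\lambda$ is regular. Moreover $\eps=0$ if and only if $\delta=wt$.
\end{proposition}

\begin{proof}
It suffices to show that $\sigma_W$ is integral on one model, for every dominant
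$\lambda$. Take $X_2$ adapted to $X_1$, and $C$ finite over $X_1\times X_2$. By
Lemma \ref{dimension}, the generic points of $C_{\Fp}$ are ordinary and off the
boundary. By \ref{recall}(b), $\varphi$ is given there by the Levi component of an
element of $G(\Z_p)t(p)^{-1}G(\Z_p)$ lying in a parabolic. After multiplication by
$p^{\pr\lambda t}$, this element preserves the Weyl module of $G$ of highest
weight $\lambda$, and its Levi component preserves the associated graded module.
Since $w\lambda$ is a weight of that module,
$\pr{w\lambda}\delta\leq\pr\lambda t$.
\end{proof}

\section{Dynamics of the degree}

Let $\chi_1,\dots,\chi_r$ be the distinct weights of $V$, with multiplicities
$r_i$. We call $t$ \emph{generic} if it is dominant, regular, and not orthogonal
to any nonzero character $\sum n_i\chi_i$ with $|n_i|\leq2g$.

A point of $\Sh_{Nt}$ factors canonically as a chain $x_0\to\dots\to x_N$ of
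points of $\Sh_t$. In a suitable trivialization, the Tate module of $x_j$ is
$t(p)^jV_{\Z_p}$. We write $\delta_j$ and $\eps_j$ for the invariants of the step
$x_{j-1}\to x_j$. Let $\cJ=(p,\mathrm{Ha})\subset\cO_X$, and let $\Hdg(x)$ be the
valuation of $\cJ$ at $x$.

\begin{proposition}\label{absorb}
Let $t$ be generic. There is $c>0$ such that, for all $m\geq1$ and all classical
points of $\Sh_{(2m+1)t}$,
$$\sum_{j\neq m+1}\eps_j\;\geq\;c\,m\,\Hdg(x_m).$$
A classical point of $\Sh_{2t}$ with $\eps_1=\eps_2=0$ has ordinary reduction.
\end{proposition}

Let $\chi$ be the character of $M$ giving $\det\Lie A$, and put
$$\beta_j=\pr\chi{wt-\delta_j}
=v\bigl(\det(\Lie A_{x_{j-1}}\to\Lie A_{x_j})\bigr)+\pr\chi{wt}.$$
By Proposition \ref{convex}, there is a constant $c_0>0$ with
$|\beta_j|\leq c_0\eps_j$.

\begin{lemma}\label{concave}
At a classical point of $\Sh_{2t}$, with $t$ generic, we have
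$\beta_1\geq\beta_2$. If $\beta_1=\beta_2=0$, then $x_1$ has ordinary reduction.
\end{lemma}

\begin{proof}
We extend the base field as needed. Let $L$ be the Tate module of $A_{x_1}$, let
$\mathcal G$ be the connected $p$-divisible group of its semi-abelian model, and
let $V^0\subset L[1/p]$ be the rational Tate module of $\mathcal G$. A lattice
$L'\subset L[1/p]$ defines a quasi-isogeny. Let $D(L')$ be the valuation of its
determinant on the Lie algebras of the semi-abelian models. Then
$D(p^{-1}L')=D(L')+g$, and $D(L')=D^0(L'\cap V^0)$, where $D^0$ is the analogous
function for $\mathcal G$.

Recall from \cite{Fa} the properties of the degree of a finite flat group. It is
additive and lies between $0$ and the height, and these two values characterize
\'etale and multiplicative groups. It increases under a morphism that is an
isomorphism on generic fibres, strictly so unless the morphism is an isomorphism.
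Applied to $L'/(L'\cap L'')\to(L'+L'')/L''$, this shows that
$$D^0(L')+D^0(L'')\leq D^0(L'\cap L'')+D^0(L'+L'')$$
for lattices in $V^0$. Since $D^0$ is increasing, $D$ satisfies the same
inequality.

Write $L=\bigoplus L_i$ for the weight decomposition, numbered so that the
integers $a_i=\pr{\chi_i}t$ decrease strictly. For $n\in\Z^r$ put
$f(n)=D(\bigoplus p^{-n_i}L_i)$. Write $1_S$ for the indicator vector of a subset
$S$. If $S$ is the set where $n$ reaches its maximum $N$, the inequality applied
to $n$ and to the constant vector $N-1$ gives $f(n)\leq f(n-1_S)+f(1_S)$. By
induction,
\begin{align*}
f(a)&\leq a_rg+\sum_{i<r}(a_i-a_{i+1})f(1_{\leq i}),\\
f(-a)&\leq-a_1g+\sum_{i<r}(a_i-a_{i+1})f(1_{>i}).
\end{align*}
We also have $f(1_{\leq i})+f(1_{>i})\leq g$. Therefore
$\beta_2-\beta_1=f(a)+f(-a)\leq0$.

Suppose that $\beta_1=\beta_2=0$, so that all these inequalities are equalities.
The number $f(1_S)$ is the degree of the closure $H_S\subset\mathcal G[p]$ of the
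set of points lying in $\bigoplus_{i\in S}L_i/p$. The source and target of
$H_{\leq i}\times H_{>i}\to\mathcal G[p]$ both have degree $g$. This map is thus a
closed immersion with \'etale cokernel, and it is an isomorphism because
$\mathcal G[p]$ is connected. The resulting projectors commute, as one sees on the
generic fibre. Hence $\mathcal G[p]=\prod H_i$, with $H_i$ of height at most
$r_i$. The degree $h_i$ of $H_i$ is an integer, since $\omega_{H_i}$ is a direct
factor of $\omega_{\mathcal G}/p$.

We now have $f(-a)=-\sum a_ih_i$. The equality $\beta_2=0$ says that
$\sum h_i\chi_i-w^{-1}\chi$ is orthogonal to $t$. Here
$w^{-1}\chi=\sum_{i\in I}r_i\chi_i$, where $I=\{i:\pr{w\chi_i}\mu=-1\}$. By
genericity, $\sum h_i\chi_i=w^{-1}\chi$. Pairing with $w^{-1}\mu$ gives
$\sum_Ih_i=\sum_Ir_i=g$. So $\prod_IH_i$ is multiplicative of order $p^g$: it is
the canonical subgroup, and $x_1$ is ordinary.
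\end{proof}

\begin{proof}[Proof of Proposition \ref{absorb}]
The last assertion follows from the lemma. On a suitable model of $\Sh_{2t}$, the
nonnegative function $\max(\beta_1,-\beta_2)$ is the valuation of an invertible
ideal. By the lemma, this ideal vanishes on the non-ordinary locus of the special
fibre. One of its powers is therefore contained in the pull-back of $\cJ$ by
$x_1$. This gives $c_1>0$ with $\max(\beta_1,-\beta_2)\geq c_1\Hdg(x_1)$.

On a chain of length $2m+1$, the sequence $(\beta_j)$ is nonincreasing. So either
the $m$ numbers $\beta_j$ with $j\leq m$, or the $m$ numbers $-\beta_j$ with
$j\geq m+2$, are all at least $c_1\Hdg(x_m)$. Take $c=c_1/c_0$.
\end{proof}

\section{Cohomological correspondences}

We treat usual and cuspidal cohomology together. The symbol $\cF^\flat$ denotes
either $\cF$ throughout, or $\cF(-\infty)$ throughout.

\subsection{The trace}\label{trace}
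Let $C$ be a model. As $X_2$ is regular, $p_2^!\cO$ is a dualizing complex. It
lies in degrees $\geq0$, and its $H^0$ is the reflexive sheaf $\omega_{C/X_2}$. For
vector bundles $\mathcal E_i$ on $X_i$, a morphism
$\mathrm Rp_{2*}p_1^*\mathcal E_1\to\mathcal E_2$ is thus a section of
$\mathcal Hom(p_1^*\mathcal E_1,p_2^*\mathcal E_2)\otimes\omega_{C/X_2}$. It is
determined on the open correspondence, and its regularity can be tested on prime
divisors. Denote by $\mathrm{Jac}$ the rational section of $\omega_{C/X_2}$ given
by the usual trace. It is the Jacobian of $p_2$; see \cite[\S2]{FP}.

\begin{lemma}\label{jacobian}
At every prime divisor of $C$, the valuation of $\mathrm{Jac}$ is at least
$\pr{\kappa_w}\delta$. This holds both in $\omega_{C/X_2}$ and in
$\omega_{C/X_2}(p_1^*\infty-p_2^*\infty)$.
\end{lemma}

\begin{proof}
Let $O$ be the local ring of the divisor and $\pi$ a uniformizer. The modules
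$\Omega_i=p_i^*\Omega^1_{X_i}(\log\infty)$ are lattices in the differentials of
its fraction field. By \ref{recall}(a), the determinant of the inclusion
$\Omega_2\subset\Omega_1+\Omega_2$ has valuation
$$\sum_{\alpha\in\Phi_{nc}^+}\max(0,\pr\alpha\delta)\;\geq\;\pr{\kappa_w}\delta.$$
Since $O$ is regular, there is a canonical map
$\bigwedge^d\Omega^1_{O/\Z_p}\to\omega_{O/\Z_p}$. If the divisor does not lie over
the boundary, it sends $\det(\Omega_1+\Omega_2)$ into $\omega_{O/\Z_p}$, and we
are done. Otherwise the elements of $\Omega_i$ are regular up to multiples of
$d\pi/\pi$, so $\det(\Omega_1+\Omega_2)\subset\pi^{-1}\omega_{O/\Z_p}$. This gives
$$v(\mathrm{Jac})\geq\pr{\kappa_w}\delta+v(p_2^*\infty)-v(\pi).$$
Both claims follow, because $v(p_i^*\infty)\geq v(\pi)$ for $i=1,2$.
\end{proof}

Let $F$ have highest weight $\kappa_w+w\lambda$, with $\lambda$ dominant. On any
model of a cover of $\Sh_t$, the section
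$$\theta_F=p^{\pr\lambda t}\varphi\otimes\mathrm{Jac}$$
has valuation at least $\pr\lambda{t-w^{-1}\delta}\geq0$. It defines a morphism
$\mathrm Rp_{2*}p_1^*\cF^\flat\to\cF^\flat$. More generally, $\theta$ will denote
a section $a\theta_F$ that is regular, where $a:F[1/p]\to F'[1/p]$ is
$M$-equivariant.

Let $R$ be $\Z_p$ or a $\Z_p$-algebra of finite cardinality. Let $E_i$ be a
perfect complex on $X_{i,R}$, and let $u:p_1^*E_1\to p_2^*E_2$ be a morphism on
$C_R$, the pull-backs being derived. Pull-back, $u$, the projection formula and
$\theta$ define an operator
$$[\theta,u]:\RG(X_1,\cF^\flat\otimes E_1)\longrightarrow
\RG(X_2,\cF'^\flat\otimes E_2).$$
We write $[\theta]$ when $E_i=\cO$ and $u=1$.

\begin{lemma}\label{tame}
The operator $[\theta,u]$ is unchanged if $C$, $X_1$, $X_2$ are replaced by
dominating models and $E_i$, $u$ by their pull-backs. In the same sense, it
commutes with pull-back and trace along the maps of \ref{recall}(c).
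\end{lemma}

\begin{proof}
Let $f_i:X_i'\to X_i$ be the maps in question, with a model $C'$ over $C$. Put
$\mathcal A_1=\mathrm Rf_{1*}\cF^\flat$ and
$\mathcal A_2=\mathrm Rf_{2*}\cF'^\flat$. These are vector bundles. The section
$\theta$ on $C'$ induces a morphism
$\mathrm Rp_{2*}p_1^*\mathcal A_1\to\mathcal A_2$. By the projection formula, the
operator upstairs is the one defined on $C$ by this morphism and by $u$. It
suffices to check that this morphism is compatible with $\theta$ under the unit
and trace maps. By \ref{trace} we may check this on the open correspondence, where
it is base change for finite \'etale traces.
\end{proof}

Now take $R=\Z/p^n$ and let the $E_i$ be vector bundles. The map $p_2$ is finite
and flat over the semi-local ring of $X_2$ at the generic points of $X_{2,\Fp}$. By
Lemma \ref{dimension}, the points of $C$ above them map to generic points of
$X_{1,\Fp}$. So $(\theta,u)$ also defines an $R$-linear map between \emph{generic
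stalks}. It is the reduction modulo $p^n$ of the usual formula
$$s\longmapsto\mathrm{Tr}_{p_2}
\bigl((p^{\pr\lambda t}a\varphi\otimes\tilde u)\,p_1^*s\bigr),$$
where $\tilde u$ is any lift of $u$ over this semi-local ring.

\begin{proposition}\label{rigid}
In this situation, an identity between linear combinations of composites of
operators $[\theta,u]$ holds in the derived category of $R$ as soon as it holds on
generic stalks.
\end{proposition}

\begin{proof}
By Lemma \ref{tame}, we may assume that each compactification is adapted to the
preceding one, and that all the terms have the same source and the same target. We
use correspondences with supports, as in \cite{CR}. For vector bundles
$\mathcal E_i$ on $X_{i,R}$ and a closed subset $Z$ of $P=(X_1\times X_2)_R$,
consider
$$H^d_Z\bigl(P,(\mathcal E_1^\vee\otimes\omega_{X_1})\boxtimes\mathcal E_2\bigr).$$
A class in this group acts by pull-back, cup product and trace. It gives maps
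$\RG(U_1,\mathcal E_1)\to\RG(U_2,\mathcal E_2)$ whenever $U_1,U_2$ are open and
$Z\cap(X_1\times U_2)\subset U_1\times U_2$. Classes are composed by cup product
and trace along the middle factor. The composite is supported on the composite
relation and acts as the composite map. By adjunction, $(\theta,u)$ defines such a
class, supported on the image of $C$. It induces both $[\theta,u]$ and the map on
generic stalks.

The difference between the two sides of our identity is thus a class supported on
a finite union $Z$ of sets as in Lemma \ref{dimension}. As $P$ is Cohen--Macaulay
of dimension $2d$, the group $H^d$ with supports in a closed set of dimension
$<d$ vanishes. So our group injects into the sum of the local cohomology groups
$H^d_z$ at the generic points $z$ of the $d$-dimensional components of $Z$.

Let $B_i$ be the product of the local rings of $X_{i,R}$ at its generic points.
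The points $z$ are closed in the smooth $B_2$-scheme $X_{1,R}\otimes_RB_2$, and
they lie in its localization $\mathrm{Spec}(B_1\otimes_RB_2)$. By local duality,
$\bigoplus H^d_z$ is the module of continuous $B_2$-linear maps from the product
of the completions of $\mathcal E_1\otimes_RB_2$ at the points $z$ to
$\mathcal E_{2,B_2}$. The image of $\mathcal E_{1,B_1}\otimes_RB_2$ is dense in
this product. Hence a class that acts as zero on generic stalks is zero.
\end{proof}

Fix a representation $F_0$ of highest weight $\kappa_w$ and put
$\theta_0=\theta_{F_0}$. The proposition has two consequences. The operator
$[\theta_0,u]$ depends only on the restriction of $u$ to the ordinary locus. And
we have
\begin{equation}\label{compose}
[\theta_0,u']\circ[\theta_0,u]=[\theta_0,u'\circ u],
\end{equation}
where the right side is computed on any model of the composite correspondence
that dominates the two given ones.

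\subsection{The ordinary projector}\label{projector}
Let $F$ have $w$-regular highest weight $\kappa_w+w\lambda$. Let $\TT_t$ be the
endomorphism $[\theta_F]$ of $\RG(X,\cF^\flat)$ defined by $\Sh_t$. Integral
operators of this kind were constructed for minuscule $t$ in \cite{FP}. By
Proposition \ref{rigid}, applied for all $n$, the $\TT_t$ satisfy the relations of
the spherical Hecke algebra. They commute, and
$$\TT_t\TT_{t'}=\TT_{t+t'}
+\sum_{t''<t+t'}n_{t''}\,p^{\pr\lambda{t+t'-t''}}\TT_{t''}
\equiv\TT_{t+t'}\pmod p,$$
with integers $n_{t''}$. The endomorphism ring of $\RG(X,\cF^\flat)$ is finite
over $\Z_p$, so the idempotent $e=\lim\TT_t^{N!}$ exists. We take $t$ regular.
Then $e$ does not depend on $t$, since for any $t'$ the operator $\TT_{t'}$
divides a power of $\TT_t$ modulo $p$. By Lemma \ref{tame}, $e$ commutes with
$\cH^p$.

We shall use the following form of Nakayama's lemma. Let $P,P'$ be perfect
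complexes over $R$, with endomorphisms $\TT,\TT'$ and associated idempotents
$e,e'$. Let $S:P\to P'$ and $S':P'\to P$ be morphisms whose derived reductions
modulo $p$ satisfy, for some $k\geq1$,
\begin{equation}\label{shift}
S\TT=\TT'S,\qquad S'S=\TT^k,\qquad SS'=\TT'^k.
\end{equation}
Then $e'Se:eP\to e'P'$ is an isomorphism, because it is one modulo $p$.

\section{Independence of the weight}

\begin{theorem}\label{weights}
Let $F$ and $F'$ have $w$-regular highest weights $\kappa$ and $\kappa'$,
congruent modulo $p^n$ as characters of $T(\Z_p)$. There is an
$\cH^p$-equivariant isomorphism
$$e\RG(X,\cF^\flat/p^n)\simeq e\RG(X,\cF'^\flat/p^n).$$
\end{theorem}

\subsection{Change of lattice}\label{lattice}
Suppose first that $\kappa=\kappa'$. Let $a:F[1/p]\to F'[1/p]$ be equivariant and
integral on the weight line of $\kappa$, and choose $c$ such that $p^ca$ is
integral. We claim that $a\theta_F$ is regular when $t$ is a large multiple of a
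regular dominant cocharacter.

At a vertical divisor, decompose $a\,\delta(p)^{-1}$ into weight spaces. The block
of weight $\kappa$ contributes a valuation at least $\eps$ to $a\theta_F$. Every
other block contributes at least $\eps+\pr\alpha\delta-c$, for some simple root
$\alpha$ of $M$. We have $\pr\alpha\delta\geq0$. By Proposition \ref{convex} we
also have $\pr\alpha\delta\geq\pr\alpha{wt}-c'\eps$, with $c'\geq1$ depending only
on the root system. So $\eps+\pr\alpha\delta\geq\pr\alpha{wt}/c'$, and the claim
follows.

Choose equivariant maps $j:F[1/p]\to F'[1/p]$ and $j':F'[1/p]\to F[1/p]$ that
induce inverse isomorphisms between the integral highest weight lines. Apply the
claim to $j$, $j'$, $(j'j-1)/p$ and $(jj'-1)/p$. By Proposition \ref{rigid}, the
operators $S=[j\theta_F]$ and $S'=[j'\theta_{F'}]$ satisfy (\ref{shift}) with
$k=2$. They commute with $\cH^p$ by Lemma \ref{tame}. This proves the theorem for
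$\kappa=\kappa'$.

\subsection{Change of weight on the ordinary locus}\label{iota}
We may now assume that $F=F_0\otimes W$ and $F'=F_0\otimes W'$, where $W$ and $W'$
have highest weights $\nu=w\lambda$ and $\nu'=w\lambda'$. Then
$\TT_t=[\theta_0,\sigma_W]$. Choose bases of the two highest weight lines. Between
any two of $W,W'$, denote by $\pi$ the map that matches these bases and kills the
other weight spaces.

Take $t$ generic, with $\pr\alpha t\geq n$ for all $\alpha\in\Phi^+$, and put
$\tau=(wt)(p)$. Let $C$ be a model of $\Sh_t$. Let $C^w$ be the open and closed
part of its ordinary locus where $\delta=wt$. In trivializations of $\Ig$ we have
$\varphi=k\tau^{-1}k'$ on $C^w$, with $k,k'\in M(\Z_p)$. Define
$$\iota=k\pi k':p_1^*\cW/p^n\longrightarrow p_2^*\cW'/p^n$$
on $C^w$, and put $\iota=0$ on the rest of the ordinary locus.

To see that $\iota$ is well defined, suppose $k\tau^{-1}k'=\tau^{-1}$. Let $N^\pm$
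be the unipotent radicals of the two opposite Borel subgroups of $M$. Modulo $p^n$
we have $k\in N^+h$ and $k'^{-1}=\tau k\tau^{-1}\in hN^-$, for the same
$h\in T(\Z_p)$. So $k\pi k'\equiv\nu'(h)\nu(h)^{-1}\pi\equiv\pi$. The construction
is compatible with the action of $G(\mathbb A_f^p)$.

\subsection{Absorption of the poles}
We may assume that $p_1^{-1}\cJ\cdot\cO_C$ is invertible. For some $s\geq0$, the
map $\iota$ extends to a section of
$\mathcal Hom(p_1^*\cW,p_2^*\cW')\otimes(p_1^{-1}\cJ\cdot\cO_C)^{-s}$ over
$C_{\Z/p^n}$. Choose $m\geq1$ with $cm\geq s$, where $c$ is the constant of
Proposition \ref{absorb}, and put $N=2m+1$. Take a model of $\Sh_{Nt}$ that maps
to $C$ by each of the $N$ steps, and consider
$$u=\underbrace{\sigma_{W'}\circ\dots\circ\sigma_{W'}}_{m}\circ\,\iota\circ
\underbrace{\sigma_W\circ\dots\circ\sigma_W}_{m}.$$
By Propositions \ref{convex} and \ref{absorb}, the tensor product of the two outer
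blocks has valuation at least $s\,\Hdg(x_m)$ at every classical point. By
normality, it is divisible by the pull-back of $\cJ^s$ by $x_m$. Hence $u$ is a
morphism on the whole model modulo $p^n$.

Put $S=[\theta_0,u]$. It commutes with $\cH^p$, by Lemma \ref{tame} and because it
depends only on $u$ over the ordinary locus. Exchanging $W$ and $W'$, with $m$
large enough for both, gives $S'$.

\subsection{End of the proof}
We check (\ref{shift}) for the operators $\TT_{Nt}$, with $k=2$. By
(\ref{compose}), each side of each identity is given by a product of $2N$ maps
$\sigma_W$, $\sigma_{W'}$ or $\iota$ on the same chain of isogenies. We need only
compare these products modulo $p$ on the ordinary locus. There each factor
vanishes unless its step has $\delta=wt$, in which case it equals $k_j\pi k_j'$.

For $k\in M(\Fp)$ we have $\pi k\pi=\gamma(k)\pi$, where $\gamma$ is the highest
weight matrix coefficient of the representation in the middle. For $W$, it equals
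$\nu(h)$ if $k\in N^-hN^+$. It vanishes off the big cell, because $\nu$ is regular
for $M$. As $\nu\equiv\nu'$ modulo $p$ on $T(\Z_p)$, the function $\gamma$ is the
same for $W$ and $W'$. The product of the $2N$ factors therefore depends only on
its source and its target. This gives the three identities, and Theorem
\ref{weights} is proved. \qed

\section{Construction of the Hida complexes}

\subsection{Statement of the main theorem}
With the notation $\cF^\flat$, the result announced in the introduction reads as
follows.

\begin{theorem}\label{main}
There are a perfect complex of $\Lambda$-modules $\MM_w$ and a homomorphism
$\cH^p\to\mathrm{End}_{D(\Lambda)}(\MM_w)$ such that
$$\MM_w\otimes^{\mathrm L}_{\Lambda,\kappa}\Z_p\simeq e\RG(X,\cF^\flat)$$
equivariantly, for every $F$ of $w$-regular highest weight $\kappa$. If the
Shimura variety is compact and $p$ lies outside a finite set depending only on
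that variety, then $\MM_w$ is a finite projective module in degree $\ell(w)$.
\end{theorem}

We first define ordinary cohomology for coefficients that live on the ordinary
locus. We then prove the existence of $\MM_w$, and finally its concentration.

\subsection{Coefficients on the ordinary locus}\label{Phi}
For an $M$-dominant $\nu$, let $\nabla(\nu)$ be the module of regular functions on
$M$ with $f(xhn)=\nu(h)^{-1}f(x)$ for $h\in T$ and $n\in N^-$. Under left
translation it has highest weight $\nu$. Fix a regular dominant $\lambda_0$ and
put $W_m=\nabla(m!\,w\lambda_0)$. Fix also $t=2t_0$ with $t_0$ generic, and define
$\tau$, $C$ and $C^w$ as in \ref{iota}.

We may assume that the ideal $\cK$ generated by the entries of $\sigma_{W_1}$ is
invertible. The map $\sigma_{W_1}$ is the composite of those of the two steps of
type $t_0$. So the last assertion of Proposition \ref{absorb} shows that the zero
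set of $\cK$ is $C_{\Fp}\smallsetminus C^w$. By normality, the entries of
$\sigma_{W_m}$ lie in $\cK^{m!}$.

Let $R$ be a $\Z_p$-algebra of finite cardinality. Let $E$ be a perfect complex on
$X_R$, and $u:p_1^*E\to p_2^*E$ a morphism defined only on $C^w_R$. For perfect
complexes on $C_R$ we have
$$\mathrm{Hom}_{C^w_R}(E_1,E_2)
=\varinjlim_s\mathrm{Hom}_{C_R}(E_1,E_2\otimes\cK^{-s}).$$
A representative of $u$ thus gives an extension of $u\otimes\sigma_{W_m}$ to $C_R$
for large $m$. Two representatives give the same extension for large $m$. Let
$\Psi(E,u)$ be the sequence of the ordinary parts of the complexes
$$\RG(X,\cF_0^\flat\otimes E\otimes\cW_m)\quad\text{for the operators}\quad
[\theta_0,u\otimes\sigma_{W_m}].$$
We view it in the category of sequences of perfect complexes over $R$, in which
objects and morphisms need only be given for large $m$. The construction is
additive and commutes with derived change of $R$.

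A morphism $f:E\to E'$ compatible with $u$ and $u'$ on $C^w_R$ induces a morphism
$\Psi(f)$. It has the following property.
\begin{quote}
$(*)$ If there is $z:p_1^*E'\to p_2^*E$ on $C^w_R$ with $u=z\circ p_1^*f$ and
$u'=p_2^*f\circ z$, then $\Psi(f)$ is an isomorphism.
\end{quote}
Indeed, for large $m$ the maps $f$ and $[\theta_0,z\otimes\sigma_{W_m}]$ satisfy
(\ref{shift}) with $k=1$. In particular, $\Psi$ inverts the morphisms that are
isomorphisms on $X_R^\ord$. Morphisms on $X_R^\ord$ are fractions whose
denominators are lifts of powers of $\mathrm{Ha}$. It follows that $\Psi$ is
functorial for morphisms defined only on $X_R^\ord$, and that $(*)$ holds for
them.

A \emph{coefficient system} is a finite free $R$-module $I$ with a smooth action
of $M(\Z_p)$ and an endomorphism $u$ such that $uk=(\tau^{-1}k\tau)u$ for
$k\in M(\Z_p)\cap\tau M(\Z_p)\tau^{-1}$. Through $\Ig$ it gives a vector bundle
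$\mathcal I$ on $X_R^\ord$. The rule $k\tau^{-1}k'\mapsto kuk'$ gives a morphism
$p_1^*\mathcal I\to p_2^*\mathcal I$ on $C^w_R$. The complex
$\mathcal I\oplus\mathcal I[1]$ has class zero in $K_0$, so it extends to a
perfect complex $E$ on $X_R$ by \cite[5.2.2]{TT}. We put $\Psi(I)=\Psi(E,u\oplus0)$.

This is functorial in $I$ and canonically independent of $E$. If $\mathcal I$
itself extends, we may use that extension instead, by additivity. The definition
applies at every tame level. By Lemma \ref{tame}, these objects are related by
pull-back, trace and conjugation maps. The maps satisfy the double coset
relations, which can be checked generically on the vector bundles of
\ref{recall}(c). So $\cH^p$ acts on $\Psi(I)$, functorially in $I$ and $R$.

\medskip
Let $\psi:T(\Z/p^n)\to R^\times$ be a character. For $k\geq n\geq1$, let
$I_k(\psi)$ be the module of functions $f:M(\Z/p^k)\to R$ with
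$f(xhy)=\psi(h)^{-1}f(x)$ for $h\in T$ and $y\in N^-$. View such an $f$ as a
function on $M(\Q_p)/N^-(\Q_p)$ by extending it by zero, and put
$$(uf)(x)=f(\tau x\tau^{-1}),\qquad x\in M(\Z_p).$$
In the Iwasawa decomposition we have
$\tau x\tau^{-1}\in M(\Z_p)\eta(p)^{-1}N^-(\Q_p)$, where $\eta$ is a sum of
positive coroots of $M$. Moreover $\eta=0$ exactly when $x$ lies in the big cell
$N^+TN^-$ modulo $p$. So $uf$ is supported on this cell, and $I_k(\psi)$ is a
coefficient system.

\begin{lemma}\label{induced}
The inclusion $I_k(\psi)\subset I_{k+1}(\psi)$ induces an isomorphism under
$\Psi$. Let $\nu=w\lambda$, where $\pr\lambda{\alpha^\vee}\geq n$ for all
$\alpha\in\Phi^+$, and equip $\nabla(\nu)$ with $p^{\pr\lambda t}\tau^{-1}$. Then
the restriction map $\nabla(\nu)/p^n\to I_n(\nu)$ is a morphism of coefficient
systems, and it induces an isomorphism under $\Psi$.
\end{lemma}

\begin{proof}
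Conjugation by $\tau$ contracts $N^+$. So $u$ maps $I_{k+1}(\psi)$ into
$I_k(\psi)$, and $(*)$ gives the first assertion.

The operator on $\nabla(\nu)$ is also $f\mapsto f(\tau x\tau^{-1})$, where $f$ is
now an algebraic function. Off the big cell its values are divisible by
$p^{\pr\nu\eta}$, hence by $p^n$. So restriction commutes with the operators. To
show that it induces an isomorphism, we may reduce modulo $p$. By the first
assertion we may then take $n=1$. Let $f_\nu$ be the highest weight vector with
$f_\nu(1)=1$. It vanishes off the big cell. On both $\nabla(\nu)/p$ and $I_1(\nu)$
the operator is $f\mapsto f(1)f_\nu$, so $(*)$ applies again.
\end{proof}

\subsection{Proof of existence}
Put $R_n=(\Z/p^n)[T(\Z/p^n)]$, so that $\Lambda=\varprojlim R_n$. Let $\psi_n$ be
the tautological character times $\kappa_w^{-1}$, and put
$\Psi_n=\Psi(I_n(\psi_n))$. By Lemma \ref{induced},
$$\Psi_{n+1}\otimes^{\mathrm L}R_n\simeq\Psi_n.$$
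Let $F$ have $w$-regular highest weight $\kappa$. Choose $\nu$ as in the lemma,
with $\kappa_w+\nu\equiv\kappa$ modulo $p^n$ on $T(\Z_p)$. The lemma identifies
the $m$-th term of $\Psi_n\otimes^{\mathrm L}_\kappa\Z/p^n$ with the ordinary
cohomology modulo $p^n$ of $F_0\otimes\nabla(\nu)\otimes W_m$. For large $m$, the
highest weight of this representation is congruent to $\kappa$. Theorem
\ref{weights} then gives
\begin{equation}\label{special}
\Psi_n\otimes^{\mathrm L}_\kappa\Z/p^n\simeq e\RG(X,\cF^\flat/p^n),
\end{equation}
where the right side is a constant sequence. All these isomorphisms commute with
$\cH^p$.

We remove the index $m$ by the ultraproduct form of Taylor--Wiles patching
\cite{Sc}. Every maximal ideal of $R_n$ comes from a $w$-regular weight. By
(\ref{special}), the minimal projective models of the terms of $\Psi_n$ therefore
have bounded ranks and degrees. As $R_n$ is finite, they fall into finitely many
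isomorphism classes. Fix a non-principal ultrafilter on the integers $m$, and let
$\MM_{w,n}$ be the ultraproduct of these complexes. It is a perfect complex over
$R_n$, on which $\cH^p$ acts by functoriality. We have
$\MM_{w,n+1}\otimes^{\mathrm L}R_n\simeq\MM_{w,n}$, and (\ref{special}) holds for
$\MM_{w,n}$.

A quasi-isomorphism between minimal complexes is an isomorphism. So the minimal
models of the $\MM_{w,n}$ form a projective system, whose limit $\MM_w$ is a
perfect complex over $\Lambda$. Groups of morphisms between perfect complexes over
$R_n$ are finite. Hence
$\mathrm{End}(\MM_w)=\varprojlim\mathrm{End}(\MM_{w,n})$, and $\cH^p$ acts on
$\MM_w$. For fixed $F$, the equivariant isomorphisms
$\MM_w\otimes^{\mathrm L}_\kappa\Z/p^n\simeq e\RG(X,\cF^\flat/p^n)$ form a
projective system of nonempty finite sets. An element of its limit gives the
isomorphism over $\Z_p$. This proves the first assertion of Theorem \ref{main}.

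\subsection{Proof of concentration}
Assume that the Shimura variety is compact. Let $Y=\cM/TN^-$ be the flag bundle
over $X$, of dimension $n$ over the base, with its line bundles $\cL_\nu$. For
$M$-dominant $\nu$, Kempf's vanishing theorem shows that $\cL_\nu$ has the same
cohomology as the bundle of $\nabla(\nu)$.

We use a theorem of Arapura \cite{Ar}, in the form given by Totaro
\cite[Theorem 5.1]{To}. Consider a connected reduced projective scheme of
dimension $n$ over a field of characteristic $p$, with a $2n$-Koszul very ample
bundle $\cO(1)$. Suppose that a line bundle $\cL$ satisfies
\begin{equation}\label{totaro}
H^{q+i}(\cL(-n-i))=0\qquad\text{for all }i\geq1.
\end{equation}
Then $H^i(\cL^{p^b}\otimes\mathcal N)=0$ for every coherent sheaf $\mathcal N$,
all $i>q$ and all large $b$. The Koszul condition holds for large powers of any
ample bundle, and it is open in families \cite[\S1]{To}.

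Over $\mathbb C$, the curvature of the invariant metric on $\cL_\nu$ has one
eigenvalue for each $\alpha\in\Phi^+$. With our conventions, its sign is that of
$\pr\nu{\alpha^\vee}$ \cite[\S4]{GS}. For $\nu=w\lambda_0$, the curvature is thus
nondegenerate with exactly $\ell(w)$ negative eigenvalues. By Andreotti and Grauert
\cite{AG}, a line bundle with at least $n-q$ positive eigenvalues has large powers
that kill the cohomology of any given coherent sheaf in degrees $>q$. So for some
$N$, condition (\ref{totaro}) holds for $\cL=\cL_{Nw\lambda_0}$ with $q=\ell(w)$,
and for $\cL^{-1}$ with $q=n-\ell(w)$.

These objects are defined over a number field and spread out over an open subset
of its ring of integers. At almost all primes the result agrees with the canonical
models. By semicontinuity, our finitely many conditions hold on the geometric
components of $Y_{\Fp}$ for all $p$ outside a finite set. For such $p$, the theorem
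quoted above and Serre duality show that every line bundle $\mathcal N$ satisfies
$$H^i(Y_{\Fp},\cL^{p^b}\otimes\mathcal N)=0\qquad
\text{for }i\neq\ell(w)\text{ and large }b.$$

Let $\kappa$ be $w$-regular and take $\mathcal N=\cL_\kappa\otimes\cL^{-1}$. The
weight $\kappa+N(p^b-1)w\lambda_0$ is $w$-regular, and it is congruent to $\kappa$
modulo $p$ on $T(\Z_p)$. By the first assertion of Theorem \ref{main}, the complex
$\MM_w\otimes^{\mathrm L}_{\Lambda,\kappa}\Fp$ lies in degree $\ell(w)$. This
covers every maximal ideal of $\Lambda$. So the minimal model of $\MM_w$ has a
single term, in degree $\ell(w)$, and Theorem \ref{main} is proved. \qed

\begin{thebibliography}{BCGP}

\bibitem[AG]{AG} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour
la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).

\bibitem[Ar]{Ar} D. Arapura, \emph{Partial regularity and amplitude}, Amer. J.
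Math. 128 (2006).

\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Abelian
surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134
(2021).

\bibitem[BP1]{BP1} G. Boxer and V. Pilloni, \emph{Higher Hida and Coleman theories
on the modular curve}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[BP2]{BP2} G. Boxer and V. Pilloni, \emph{Higher Hida theory for Siegel
modular forms}, available on the authors' web pages.

\bibitem[BPS]{BPS} S. Bijakowski, V. Pilloni and B. Stroh, \emph{Classicit\'e de
formes modulaires surconvergentes}, Ann. of Math. 183 (2016).

\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, \emph{Vanishing of the
higher direct images of the structure sheaf}, Compos. Math. 151 (2015).

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the
cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

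\bibitem[Fa]{Fa} L. Fargues, \emph{La filtration de Harder--Narasimhan des
sch\'emas en groupes finis et plats}, J. reine angew. Math. 645 (2010).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian
varieties}, Springer, 1990.

\bibitem[FP]{FP} N. Fakhruddin and V. Pilloni, \emph{Hecke operators and the
coherent cohomology of Shimura varieties}, arXiv:1910.03790.

\bibitem[Gr]{Gr} G. Grossi, \emph{Higher Hida theory for Hilbert modular varieties
in the totally split case}, arXiv:2106.05666.

\bibitem[GS]{GS} P. Griffiths and W. Schmid, \emph{Locally homogeneous complex
manifolds}, Acta Math. 123 (1969).

\bibitem[Ha1]{Ha1} P. Hamacher, \emph{The geometry of Newton strata in the
reduction modulo $p$ of Shimura varieties of PEL type}, arXiv:1312.0490.

\bibitem[Ha2]{Ha2} P. Hamacher, \emph{The almost product structure of Newton
strata in the deformation space of a Barsotti--Tate group with crystalline Tate
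tensors}, arXiv:1601.03131.

\bibitem[Hi]{Hi} H. Hida, \emph{Control theorems of coherent sheaves on Shimura
varieties of PEL type}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[Ki]{Ki} M. Kisin, \emph{Integral models for Shimura varieties of abelian
type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[La]{La} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura
varieties}, Princeton University Press, 2013.

\bibitem[Le]{Le} S. Y. Lee, \emph{Eichler--Shimura relations for Shimura varieties
of Hodge type}, arXiv:2006.11745.

\bibitem[LPSZ]{LPSZ} D. Loeffler, V. Pilloni, C. Skinner and S. L. Zerbes,
\emph{Higher Hida theory and $p$-adic $L$-functions for $\mathrm{GSp}(4)$},
arXiv:1905.08779.

\bibitem[LS]{LS} K.-W. Lan and J. Suh, \emph{Vanishing theorems for torsion
automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161
(2012).

\bibitem[MP]{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral
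models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52
(2019).

\bibitem[Pi1]{Pi1} V. Pilloni, \emph{Sur la th\'eorie de Hida pour le groupe
$\mathrm{GSp}_{2g}$}, Bull. Soc. Math. France 140 (2012).

\bibitem[Pi2]{Pi2} V. Pilloni, \emph{Higher coherent cohomology and $p$-adic
modular forms of singular weights}, Duke Math. J. 169 (2020).

\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Sous-groupes canoniques partiels},
arXiv preprint, 2009.

\bibitem[Sc]{Sc} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate
tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[To]{To} B. Totaro, \emph{Line bundles with partially vanishing
cohomology}, J. Eur. Math. Soc. 15 (2013), arXiv:1007.3955.

\bibitem[TT]{TT} R. Thomason and T. Trobaugh, \emph{Higher algebraic $K$-theory of
schemes and of derived categories}, The Grothendieck Festschrift III,
Birkh\"auser, 1990.

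\bibitem[We]{We} T. Wedhorn, \emph{Congruence relations on some Shimura
varieties}, J. reine angew. Math. 524 (2000).

\bibitem[Zh]{Zh} X. Zhang, \emph{Hida theory for Shimura varieties of Hodge type},
arXiv:2104.11941.

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in
mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}
\end{document}
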